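\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,times}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{example}{Example}
\newcommand{\para}[1]{\medskip\noindent{\bf #1}}
\newcommand{\E}{\mathsf{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\eps}{\epsilon}

\title{Structure-Aware Sampling for Every Structure:\\
Optimal Sizes for Relative and Absolute Error}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The number of keys that a weighted sample needs depends on the structure of the queries it must answer. Sharp bounds have mostly been found one structure at a time. We prove two bounds that hold for all structures.

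For relative error, every family of ranges with chain length $L$ admits an unbiased sample of $O(L/\eps^2)$ keys that estimates every range within a factor $1\pm\eps$. Every family requires $L$ keys on some input, and some require $\Omega(L/\eps^2)$. This removes all logarithmic factors from the weighted sparsification theorem of Brakensiek and Guruswami. One elementary argument thus gives linear-size sparsifiers for graph cuts, hypergraph cuts, linear codes over any field, and matroids.

For absolute error, we show that a single parameter of the query family determines the optimal sample size up to a constant factor, while the error changes by only a factor $1\pm\eta$. It follows that any summary of $B$ bits with error $\eps$ is matched by an unbiased sample of $O_\eta(B+1)$ keys with error $(2+\eta)\eps$.

Both results use one rounding step, which generalizes pair aggregation and is carried out by linear programming.
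\end{abstract}

\section{Introduction}

Suppose that a large table of weighted records is to be replaced by a small summary, from which sums over subsets of the records will later be estimated. A sample is a convenient choice. It consists of real records, a query runs on it unchanged, and its estimates can be made unbiased. The subsets of interest, called {\em ranges}, are rarely arbitrary, and the sample should exploit whatever structure they have.

\begin{example}\label{eg:filters}
An operator records the volume of every flow in a network and maintains $N$ filters. Each filter matches some set of flows, and the sets overlap in no particular pattern. An analyst may ask for the traffic matched by any union of filters, and wants small relative error even when the answer is tiny. There can be $2^N$ such queries. How many flows must be kept?
\end{example}

Cohen, Cormode and Duffield~\cite{CCD} showed how to build samples that respect an order, a hierarchy, or a product of these. Their aim was to retain the convenience of sampling while matching the accuracy of summaries designed for range queries. They bounded the range discrepancy for those three structures, and compared samples with wavelets, q-digests and sketches experimentally. The discrepancy of boxes has since been determined~\cite{Wei,Wengiel}, by arguments particular to boxes.

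Two general questions remain. How many keys does a given structure require? And can a dedicated summary ever be much smaller than the best sample?

For relative error, the closest answer is due to Brakensiek and Guruswami~\cite{BG}. A {\em chain} is a sequence of keys $i_1,\ldots,i_L$ and ranges $R_1,\ldots,R_L$ with
\[
i_j\in R_j \qquad\text{and}\qquad i_k\notin R_j \ \text{ for all } k>j .
\]
The {\em chain length} $L$ is the length of a longest chain. The {\em non-redundancy} $r\le L$ is defined in the same way, with $i_k\notin R_j$ required for all $k\ne j$. They proved that $O(L\log^6 n/\eps^2)$ of the $n$ keys suffice for weighted data, that $O(r\log^6 n/\eps^2)$ suffice for unit weights, and that $L$ and $r$ are the respective lower bounds. For absolute error, the standard method halves the data repeatedly using low-discrepancy colorings, and pays the sum of the errors of all the halvings. Appendix~\ref{app:background} discusses earlier work further.

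\subsection{Our Contributions}

We introduce a rounding step in which random signs decide which keys gain weight and which lose it, and a linear program decides the amounts. It yields the following results. All the samples are unbiased, and their size and error bounds hold with probability one.

\begin{itemize}
\item For relative error $\eps$, every family of ranges has samples of size $O(L/\eps^2)$. For unit weights the size is also $O(r\log n/\eps^2)$ (Theorem~\ref{thm:rel}). In particular, for constant $\eps$ the worst-case sample size of {\em every} family is $\Theta(L)$. In Example~\ref{eg:filters}, $O(N/\eps^2)$ flows suffice. The main step is a reduction from relative error to the ordinary discrepancy of unions of ranges (Lemma~\ref{lem:transfer}).

\item For absolute error, let $d(\eps)$ be the size of a largest set of keys on which the queries separate any two disjointly supported distributions by more than $\eps$. Then $O(d(\eps)\log(2/\eta))$ keys achieve error $(1+\eta)\eps$, while $\eta\, d(\eps)$ keys cannot achieve error $(1-\eta)\eps$ (Theorem~\ref{thm:abs}). Nothing is assumed about the queries or about how $d(\eps)$ grows.

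\item Lower bounds in terms of $L$ and $d(\eps)$ apply to arbitrary summaries. Hence the bit size of any dedicated summary bounds the number of keys in a sample of comparable accuracy (Corollary~\ref{cor:summary}).
\end{itemize}

\para{Construction Cost.}
The algorithms need only a list of the queries and an upper bound on the relevant parameter. For relative error they solve an expected $O(\log n)$ linear programs, each with at most $n$ variables and two constraints per query and per key. For absolute error they solve polynomially many. They work in main memory, and we have not optimized the constants.

\para{Scope.}
Our samples are not {\sc VarOpt} samples, because the adjusted weights are chosen by the algorithm and not by an IPPS threshold. On subsets outside the query family we claim unbiasedness only. A {\sc VarOpt} sample of the same size can be stored alongside if tail bounds on such subsets are needed.

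\section{Sign-guided aggregation}\label{sec:agg}

A data set is a vector $w\ge0$ of weights on a set $K$ of $n$ keys. A query is a function $f:K\to\R$, and we write $f(x)=\sum_i f(i)x_i$. A range $R$ is a $0/1$ query, and we write $x(R)$ for its value. The family $\cF$ of queries is finite. A {\em sample} is a random vector $a\ge0$ of adjusted weights, supported within the support of $w$. Its {\em size} is the number of positive entries, and it is {\em unbiased} if $\E[a]=w$.

\para{Defining moves.}
We change the weights by adding vectors that disturb the queries little. A set $\cC\subseteq\R^m$ is a {\em move system of order $d\ge1$} if
\begin{itemize}
\item[(i)] $\cC=-\cC$, and the intersection of $\cC$ with each closed orthant is a closed convex cone;
\item[(ii)] every set of $d+1$ coordinates contains the support of a nonzero vector of $\cC$.
\end{itemize}
The vectors with sum zero form a move system of order $1$, and pair aggregation~\cite{CCD} uses its members with two nonzero entries. In general, (ii) promises only some move on each small set, with no control over its shape. The next step converts this promise into one move that affects many keys fully.

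Given capacities $c_i>0$ and signs $g\in\{\pm1\}^m$, {\sc Aggregate}$(\cC,c,g)$ returns a solution of
\begin{equation}\label{eq:agg}
\text{maximize } \sum_i g_ix_i \qquad\text{subject to}\quad x\in\cC,\quad 0\le g_ix_i\le c_i\ \text{ for all } i .
\end{equation}
For the move systems below, this is a linear program. Coordinate $i$ is {\em saturated} if $|x_i|=c_i$. We call $g$ {\em bad} if some solution of \eqref{eq:agg} saturates fewer than $m/10$ coordinates. Appendix~\ref{app:count} proves the following.

\begin{lemma}\label{lem:count}
If $\cC$ has order $d$ and $m\ge20d$, then at most $2^{0.86m}$ sign vectors are bad. In particular, a uniformly random $g$ is bad with probability less than $1/4$.
\end{lemma}

\begin{algorithm}[t]
\caption{{\sc Thin}$(w,\cC)$}\label{alg:thin}
\begin{algorithmic}[1]
\State Split the $m$ keys of positive weight into sets $A$ and $B$, each of size at least $\lfloor m/2\rfloor$
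\For{$P\in\{A,B\}$}
\Repeat
\State $x_P\gets$ {\sc Aggregate} on the coordinates $P$, with capacities $w$ and random signs
\Until{$x_P$ saturates at least $|P|/10$ coordinates}
\EndFor
\State Negate $x_A$ if needed, so that at least half of its saturated coordinates are negative
\State Negate $x_B$ if needed, so that at least half of its saturated coordinates are positive
\State \textbf{return} $w+(x_A+x_B)$ or $w-(x_A+x_B)$, each with probability $1/2$
\end{algorithmic}
\end{algorithm}

\para{Thinning.}
Algorithm~\ref{alg:thin} uses two such moves to discard a constant fraction of the keys without bias.

\begin{lemma}\label{lem:thin}
Let $w$ have $m\ge40d$ positive entries, and let $\cC$ be a move system of order $d$ on them. Then {\sc Thin} returns $w+x$, where $\E[x]=0$, $x\in\cC$ and $|x_i|\le w_i$ for all $i$. The result has at most $0.98m$ positive entries.
\end{lemma}

\begin{proof}
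The vectors of $\cC$ supported in $A$ form a move system of order $d$, and likewise for $B$. Both sets have at least $20d$ keys, so each trial succeeds with probability at least $3/4$. The vectors $x_A$ and $x_B$ have disjoint supports. They therefore lie in a common orthant, and their sum is in $\cC$. The final coin flip gives mean zero. One outcome empties at least $|A|/20$ keys and the other at least $|B|/20$, and $\lfloor m/2\rfloor/20\ge m/50$.
\end{proof}

\section{Relative error}\label{sec:rel}

\begin{theorem}\label{thm:rel}
Consider a family of ranges with chain length $L\ge1$ and non-redundancy $r$, and let $0<\eps<1$. Every data set $w$ has an unbiased sample $a$, every outcome of which satisfies
\[
|a(R)-w(R)|\le\eps\,w(R)\qquad\text{for all ranges } R,
\]
and has size
\begin{itemize}
\item[(i)] $O(L/\eps^2)$, or alternatively
\item[(ii)] $O(r\log(2n\Lambda)/\eps^2)$, if the positive weights lie in $[1,\Lambda]$.
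\end{itemize}
The implied constants are absolute.
\end{theorem}

The difficulty is that light ranges must be preserved very precisely, so a random half of the keys will usually fail on some of them. We show that it can be repaired. The number of light ranges plays no role; what matters is how well the random half splits {\em unions} of ranges.

\para{From discrepancy to relative error.}
We work with any family of nonnegative queries. Given positive weights $v$ on a set $I$ of keys, a {\em level set} is a set $\{i\in I: v_if(i)\ge t\}$ with $f\in\cF$ and $t>0$. Let $\cG(v)$ consist of all unions of level sets, including the empty union.

\begin{lemma}\label{lem:transfer}
Let $\Delta>0$, and suppose that $g\in\{\pm1\}^I$ satisfies $|\sum_{i\in G}g_i|\le\Delta$ for all $G\in\cG(v)$. Put $\delta=4\Delta/|I|$. Then there is $u\in[-1,1]^I$ with $\|u\|_1\ge|I|/2$ and
\begin{equation}\label{eq:balanced}
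\Big|\sum_{i\in I}u_iv_if(i)\Big|\le\delta\sum_{i\in I}v_if(i)\qquad\text{for all } f\in\cF .
\end{equation}
\end{lemma}

\begin{proof}
Maximize $\sum_i g_iu_i$ over $u\in[-1,1]^I$ subject to \eqref{eq:balanced}. It suffices to show that the optimum is at least $|I|/2$. By linear programming duality, there are multipliers $\alpha_f,\beta_f\ge0$ for which the optimum equals
\begin{equation}\label{eq:dual}
\sum_{i\in I}\big(|g_i-p_i+q_i|+\delta(p_i+q_i)\big),\qquad
p_i=v_i\sum_f\alpha_ff(i),\quad q_i=v_i\sum_f\beta_ff(i).
\end{equation}
Let $\phi(t)=(1-e^{-\delta t})/\delta$. We claim that for $\sigma=\pm1$ and $p,q\ge0$,
\begin{equation}\label{eq:pointwise}
|\sigma-p+q|+\delta(p+q)\ \ge\ 1-\sigma\big(\phi(p)-\phi(q)\big).
\end{equation}
Exchanging $p$ and $q$ if necessary, we may take $\sigma=1$. If $p\le q$, the left side is at least $1+q-p$, which suffices because $\phi'\le1$. If $p>q$, put $z=\min\{p-q,1\}$. The left side is at least $1-z+\delta p$, while
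\[
\phi(p)-\phi(q)\ge ze^{-\delta p}\ge z(1-\delta p)\ge z-\delta p .
\]
This proves \eqref{eq:pointwise}.

Now give each query an independent exponential variable $T_f$ of rate $\alpha_f$, with $T_f=\infty$ when $\alpha_f=0$. The random set
\[
G=\bigcup_f\,\{i\in I:\ v_if(i)\ge T_f/\delta\}
\]
belongs to $\cG(v)$. It contains $i$ with probability $1-e^{-\delta p_i}=\delta\phi(p_i)$. Hence
\[
\Big|\sum_i g_i\phi(p_i)\Big|=\frac1\delta\Big|\E\sum_{i\in G}g_i\Big|\le\frac\Delta\delta .
\]
The same bound holds for $q$. Summing \eqref{eq:pointwise} over $i$ shows that \eqref{eq:dual} is at least $|I|-2\Delta/\delta=|I|/2$.
\end{proof}

\para{Bounding the discrepancy.}
Call a set $J$ of keys {\em $v$-dominant} if for every $i\in J$ there is a query $f$ such that $v_if(i)$ is positive and exceeds $v_jf(j)$ for all other $j\in J$. Suppose that $\cG(v)$ shatters $J$. Then each $i\in J$ is cut out of $J$ by a union of level sets, hence by a single level set, and so $J$ is $v$-dominant.

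Consequently, if all $v$-dominant sets have at most $\ell$ keys, where $\ell\ge1$, then $\cG(v)$ has VC dimension at most $\ell$. The standard bound \eqref{eq:vc} of Appendix~\ref{app:background} then provides signs with $\Delta=C_0\sqrt{\ell|I|}$, and Lemma~\ref{lem:transfer} holds with
\begin{equation}\label{eq:delta}
\delta=4C_0\sqrt{\ell/|I|}.
\end{equation}

For ranges, each key $i$ of a $v$-dominant set $J$ lies in a range whose other members in $J$ are strictly lighter than $i$. Sorting $J$ by increasing weight gives a chain, so $|J|\le L$. Moreover, at most $r$ keys of $J$ have any one weight.

It remains to apply {\sc Thin} repeatedly. By \eqref{eq:delta}, a round on $m$ keys costs relative error $O(\sqrt{\ell/m})$, and these errors form a geometric series. Appendix~\ref{app:rel} gives the details. The proof of (i) applies to any nonnegative queries, with $L$ replaced by the largest size of a $v$-dominant set over all $v$.

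\para{Particular structures.}
Closing a family under unions changes neither $L$ nor $r$. So the size bounds also hold when all multi-range queries must be preserved. In each case below, $L$ is bounded directly from the definition of a chain.

\begin{itemize}
\item {\bf Unions of $N$ sets.} Each step of a chain uses a set that no earlier step used, so $L\le N$. This is Example~\ref{eg:filters}.

\item {\bf Cuts.} The keys are the edges of a graph or hypergraph on $N$ vertices, and a range consists of the edges crossing a cut. Insert the edges of a chain in reverse order. Each crosses a cut that no previously inserted edge crosses, so it reduces the number of components. Thus $L\le N-1$, and $O(N/\eps^2)$ edges suffice.

\item {\bf Codes and matroids.} If the ranges are the supports of the words of a $k$-dimensional linear code over any field, then the words of a chain are linearly independent. If they are the complements of the flats of a rank-$k$ matroid, then the keys of a chain are independent. In both cases $O(k/\eps^2)$ keys suffice.

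\item {\bf Group codes.} If the ranges are the supports of the elements of a subgroup $H$ of a product of finite groups, then a chain gives a strictly increasing sequence of subgroups. Thus $O(\log|H|/\eps^2)$ keys suffice.
\end{itemize}

\para{Optimality.}
Every family has an input that needs $L$ keys, for any $\eps<1$ (\cite{BG}; see Appendix~\ref{app:lower}). The factor $1/\eps^2$ is needed for graph cuts~\cite{ACKQWZ}. The logarithm in (ii) is needed for the prefixes of an order, which have $r=1$. Indeed, with unit weights and $\eps\le1/2$, a sample must contain a key in every interval $(4^j,4^{j+1}]$ within the order.

\section{Absolute error}\label{sec:abs}

We now allow arbitrary real-valued queries, and measure error as a fraction of the total weight $W=\|w\|_1$. Write $\|x\|=\max_{f\in\cF}|f(x)|$. A set $X$ of keys is {\em $\eps$-rigid} if
\[
\|p-q\|>\eps
\]
for all probability vectors $p,q$ with disjoint supports contained in $X$. Let $d(\eps)\ge1$ be the largest size of an $\eps$-rigid set.

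\begin{theorem}\label{thm:abs}
For every family of queries, every $\eps\ge0$ and every $0<\eta<1$:
\begin{itemize}
\item[(i)] Every data set has an unbiased sample $a$, every outcome of which has size $O(d(\eps)\log(2/\eta))$, total weight $W$, and error $\|a-w\|\le(1+\eta)\eps W$.
\item[(ii)] For some data set, every sample with total weight $W$ and size at most $\eta\,d(\eps)$ has error $\|a-w\|>(1-\eta)\eps W$.
\end{itemize}
\end{theorem}

For (ii), put unit weights on a largest rigid set. The vector $a-w$ has sum zero, and its negative part has weight at least $(1-\eta)W$. Rigidity gives the bound.

For (i), write $d=d(\eps)$. No set of $d+1$ keys is rigid, so
\begin{equation}\label{eq:cheap}
\cC=\Big\{x:\ \sum_ix_i=0,\ \ \|x\|\le\tfrac\eps2\|x\|_1\Big\}
\end{equation}
is a move system of order $d$. A move in $\cC$ costs at most $\eps$ per unit of weight that it relocates. Thinning alone could cost $\Theta(\eps W\log n)$, because the same weight is relocated in every round and here the cost per round need not decay. We therefore arrange for almost all of the weight to move at most once.

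\para{Collecting weight at a hub.}
We cut the data into many random blocks of $40d$ pieces each, and pick one block as a {\em hub}. Other blocks then pass part of their weight directly to the hub, using {\sc Aggregate}. Appendix~\ref{app:abs} describes this procedure, {\sc Collect}, and proves the following.

\begin{lemma}\label{lem:collect}
Given $\sigma\ge0$ of total weight $M>0$, {\sc Collect} returns random vectors $\rho,\sigma'\ge0$, supported within the support of $\sigma$, such that
\begin{itemize}
\item[(i)] $\E[\rho+\sigma']=\sigma$ and $\|\rho\|_1+\|\sigma'\|_1=M$;
\item[(ii)] $\rho$ has at most $40d$ keys, and $M/160\le\|\rho\|_1\le M/2$;
\item[(iii)] $\|\rho+\sigma'-\sigma\|\le\eps\|\rho\|_1$.
\end{itemize}
\end{lemma}

\para{The algorithm.}
Let $T=\lceil160\ln(5760/\eta)\rceil$ and $J=T+\lceil160\ln(50\ln n+1)\rceil$. To {\em reduce} a vector is to apply {\sc Thin}, with the move system \eqref{eq:cheap}, until at most $40d$ keys remain.
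\begin{enumerate}
\item Set $\sigma_0=w$, and for $j=0,\ldots,J-1$ let $(\rho_j,\sigma_{j+1})=\textsc{Collect}(\sigma_j)$.
\item Reduce $\sigma_J$ to obtain $a_J$. For $j=J-1,\ldots,T$, reduce $\rho_j+a_{j+1}$ to obtain $a_j$.
\item Output $a=\rho_0+\cdots+\rho_{T-1}+a_T$.
\end{enumerate}
The hubs have geometrically decreasing bounds on their weight, and step 2 combines them starting from the last. Its cost is therefore a geometric series. Appendix~\ref{app:abs} completes the calculation.

The proof uses only that $\|\cdot\|$ is a seminorm. It thus relates the approximate versions of Radon's and Carath\'eodory's theorems in every normed space. Suppose that any $d+1$ points of a set contain two disjoint subsets whose convex hulls are within distance $\eps$. Then every point of the convex hull of the set is within $(1+\eta)\eps$ of a convex combination of $O(d\log(2/\eta))$ of its points.

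\section{Comparison with dedicated summaries}\label{sec:summary}

A {\em $B$-bit summary} maps a data set to one of $2^B$ states, from which all queries are answered. It may use unlimited computation and public randomness. On each input, all its answers must be accurate with probability at least $1/2$.

\begin{corollary}\label{cor:summary}
Fix $0<\eta<1$.
\begin{itemize}
\item[(i)] If a family of queries has a $B$-bit summary with error $\eps W$ on all $0/1$ weight vectors, then every data set has an unbiased sample of size $O_\eta(B+1)$ with error $(2+\eta)\eps W$.
\item[(ii)] Suppose that a continuous map from probability vectors to $\R^k$ determines all queries to within $\eps$. Then the same conclusion holds with size $O_\eta(k+1)$.
\item[(iii)] If a family of ranges has a $B$-bit summary with relative error $1/2$ on all data sets, then for every $0<\eps<1$, every data set has an unbiased sample of size $O((B+1)/\eps^2)$ with relative error $\eps$.
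\end{itemize}
\end{corollary}

The proof is in Appendix~\ref{app:lower}. The comparison is between keys on one side and bits or real numbers on the other; storing a key and its weight takes additional bits. Read in reverse, the corollary turns lower bounds for samples into lower bounds for all summaries.

The factor $2$ in (i) and (ii) cannot be lowered. When all subsets are ranges, a summary that stores only $W$ achieves error $W/2$. A sample of $s$ out of $n$ unit-weight keys has error at least $(1-s/n)W$ on the set of keys that it omits.

\section{Concluding Remarks}

The best of both worlds sought in~\cite{CCD} is available for every structure, as far as size and range accuracy are concerned. Under absolute error, the optimal sample size is given by rigid sets. Under relative error, it lies between $L$ and $O(L/\eps^2)$, and both ends occur.

We have not determined the exact dependence on $\eps$ for each individual family under relative error. Lemma~\ref{lem:transfer} is a natural starting point, since it improves whenever the unions have discrepancy smaller than that of random signs. It also remains to find fast implementations for ranges that are given implicitly, where our linear programs are exponentially large.

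\appendix

\section{Background on Sampling and Sparsification}\label{app:background}

\subsection*{Standard Tools}

A family of sets {\em shatters} $J$ if it cuts out every subset of $J$. Its {\em VC dimension} is the largest size of a shattered set. We identify sign vectors with sets. Besides linear programming duality and the Borsuk--Ulam theorem, we use two facts about a family $\cG$ of subsets of an $m$-element set with VC dimension at most $\ell$, where $\ell\ge1$.

First, $|\cG|\le\sum_{j\le\ell}\binom mj$ by Sauer's lemma~\cite{Sauer}. Second, there is an absolute constant $C_0\ge1$ such that independent uniform signs satisfy
\begin{equation}\label{eq:vc}
\E\max_{G\in\cG}\Big|\sum_{i\in G}g_i\Big|\le C_0\sqrt{\ell m}.
\end{equation}
This is the usual consequence of Dudley's entropy integral and the packing bound for VC classes~\cite{Dudley,Haussler}.

\subsection*{Earlier Work}

\noindent{\bf Relative error.}
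Samples with relative error are usually called sparsifiers. They originate with graph cuts~\cite{BK}, for which linear size was reached by spectral methods~\cite{BSS}. Bounds with logarithmic overhead followed for hypergraphs~\cite{CKN}, codes~\cite{KPS} and matroids~\cite{Quanrud}. The general theorem of~\cite{BG} was later simplified, with logarithms of $L/\eps$ replacing those of $n$ in the weighted case~\cite{BGP}. Recent convex-geometric work, including~\cite{RR26}, reaches linear size for certain structured families. We claim no priority for special cases covered there. We know of no earlier linear-size bound for all families of ranges.

The parameters $L$ and $r$, their lower bounds, and the role of the union closure and its VC dimension all come from~\cite{BG}. Their upper bound uses an entropy argument to find good probabilities for independent sampling. Lemma~\ref{lem:transfer} instead applies unions to the dual of a rounding problem. Its exponential variables are the device familiar from min-wise sketches~\cite{Cohen}.

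\para{Absolute error.}
Maurey's sampling argument~\cite{Pisier} gives sparse convex approximations in spaces of nontrivial type. Repeated halving by low-discrepancy colorings often does better; see~\cite{RR22}. Factorization norms determine hereditary discrepancy up to logarithmic factors~\cite{MNT}, and volume bounds determine its partial-coloring version up to constants~\cite{DNTT}. When the error of halving decays polynomially with the number of keys, repeated halving already loses only a constant factor. Theorem~\ref{thm:abs} needs no decay, and loses only $1+\eta$ in the error.

By the minimax theorem, a set is $\eps$-rigid exactly when each of its bipartitions is separated, with a gap larger than $\eps$, by a convex combination of queries and their negatives. So $d(\eps)$ is a variant of the margin dimension of Alon, Gonen, Hazan and Moran~\cite{AGHM}, who bounded that dimension using discrepancy. It is also related to the $\ell_1$-embeddings studied by Elton~\cite{Elton}. Wei and Yi~\cite{WY} derived space lower bounds for planar range counting from discrepancy.

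\para{Rounding.}
Rounding a constant fraction of the coordinates at a time is Beck's partial coloring method~\cite{Beck}. Reis and Rothvoss~\cite{RR20} iterated fractional partial colorings to sparsify graphs, and our use of {\sc Thin} follows that scheme. Optimizing a random objective to find a partial coloring is due to Eldan and Singh~\cite{ES}. Sauer's lemma is used in related ways in~\cite{Elton,Gian}. Unbiased moves within a subspace underlie the cube method of survey sampling~\cite{DT}.

\section{Counting bad signs}\label{app:count}

\begin{proof}[Proof of Lemma~\ref{lem:count}]
For a set $U$ of coordinates, call $h\in\{\pm1\}^U$ {\em blocked} if no nonzero $y\in\cC$ supported in $U$ has $h_iy_i\ge0$ for all $i\in U$.

The blocked vectors on $U$ shatter no set of $d+1$ coordinates. Such a set contains the support of a nonzero $y\in\cC$, and no blocked vector agrees with the signs of $y$. By Sauer's lemma, the number of blocked vectors on $U$ is at most
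\[
\sum_{j\le m/20}\binom mj\le2^{H(1/20)m},
\]
where $H$ is the binary entropy function.

Let $x$ solve \eqref{eq:agg}, and let $U$ be its set of unsaturated coordinates. Then $g|_U$ is blocked. Otherwise there is a vector $y$ as above, lying in the same orthant as $x$. For small $t>0$, the vector $x+ty$ is then feasible and has a larger objective value.

A bad $g$ is therefore specified by a set of fewer than $m/10$ coordinates, the signs on that set, and a blocked vector on its complement. The number of choices is at most
\[
2^{H(1/10)m}\cdot2^{m/10}\cdot2^{H(1/20)m}\le2^{0.86m},
\]
since $H(1/10)<0.47$ and $H(1/20)<0.29$. Finally, $m\ge20$ gives $2^{-0.14m}<1/4$.
\end{proof}

\section{Analysis for relative error}\label{app:rel}

\begin{proof}[Proof of Theorem~\ref{thm:rel}]
{\em One round.} Let $w$ be the current weights, with $m\ge40$ positive entries. Round each down to a power of two to obtain $v$, so that $v_i\le w_i<2v_i$. Suppose that every $v$-dominant set has at most $\ell$ keys, where $\ell\ge1$. Put
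\[
d=\lfloor m/40\rfloor,\qquad C_1=640\sqrt{40}\,C_0,\qquad \gamma=C_1\sqrt{\ell/m},
\]
and define, on the support of $w$,
\[
\cC=\Big\{x:\ |f(x)|\le\gamma f(w)\cdot\frac1m\sum_i\frac{|x_i|}{w_i}\ \text{ for all } f\in\cF\Big\}.
\]
This set is symmetric, and its intersection with each orthant is a polyhedral cone.

To check that it has order $d$, take a set $I$ of $d+1>m/40$ keys. Apply Lemma~\ref{lem:transfer} to $v|_I$, with $\delta$ given by \eqref{eq:delta}, and let $x_i=u_iv_i$ on $I$. Then $\delta\le\gamma/160$, and
\[
\frac1m\sum_i\frac{|x_i|}{w_i}\ge\frac{\|u\|_1}{2m}\ge\frac{|I|}{4m}>\frac1{160},
\qquad |f(x)|\le\delta f(w).
\]
So $x$ is a nonzero member of $\cC$.

By Lemma~\ref{lem:thin}, {\sc Thin} returns an unbiased vector $w+x$ with at most $0.98m$ keys. Since $x\in\cC$ and $|x_i|\le w_i$, we have $|f(x)|\le\gamma f(w)$ for every query.

{\em Part (i).} We may take $\ell=L$ in every round. Repeat while more than $s=(400C_1)^2\ell/\eps^2$ keys remain. Counting backwards from the last round, the values of $\gamma$ sum to at most
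\[
C_1\sqrt{\ell/s}\,\sum_{k\ge0}0.98^{k/2}\le100\,C_1\sqrt{\ell/s}=\eps/4 .
\]
Each query is therefore multiplied by a factor in $[1-\eps/4,\,e^{\eps/4}]\subseteq[1-\eps/2,\,1+\eps/2]$. Each round preserves conditional expectations, so the sample is unbiased.

{\em Part (ii).} If $\eps<1/n$, keep all the keys. Otherwise put $\theta=\eps/(4n^2)$. After each round, replace every weight $w_i\in(0,\theta)$ by $\theta$ with probability $w_i/\theta$, and by $0$ otherwise. This is unbiased and adds no keys.

There are at most $\min\{n,\,50\ln n+1\}$ rounds, and each call to {\sc Thin} at most doubles a weight. All positive weights thus stay between $\theta$ and $(2n)^{O(1)}\Lambda$, so $v$ takes $O(\log(2n\Lambda))$ distinct values. A $v$-dominant set has at most $r$ keys of each value. We may therefore run the procedure of part (i) with $\ell=O(r\log(2n\Lambda))$.

Each extra rounding changes a range by at most $n\theta$, and later rounds magnify this change by at most $e^{\eps/4}\le2$. The total extra error is at most $2n^2\theta=\eps/2$. A range of positive weight has weight at least $1$, so this adds at most $\eps/2$ to its relative error. A range of weight zero is estimated exactly.
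\end{proof}

\section{Analysis for absolute error}\label{app:abs}

\begin{proof}[Proof of Lemma~\ref{lem:collect}]
Put $b=40d$, $k=n+1$ and $\alpha=M/(2kb)$. Cut from each key $i$ as many {\em atoms} of weight $\alpha$ as $\sigma_i$ allows. This gives at least $2kb-n\ge kb$ atoms. Keep $kb$ of them; their total weight is $M/2$.

For a vector $x$ indexed by atoms, let $\pi x$ be the vector on keys obtained by adding up the entries of each key's atoms. The vectors with $\sum_tx_t=0$ and $\|\pi x\|\le\frac\eps2\|x\|_1$ form a move system of order $d$. Indeed, $d+1$ atoms either belong to distinct keys, in which case \eqref{eq:cheap} supplies a move, or include two atoms of one key, between which weight moves at no cost.

{\em The blocks.} Partition the atoms uniformly at random into $k$ numbered blocks of size $b$. For blocks $P<Q$, run {\sc Aggregate} on $P\cup Q$ with capacities $\alpha$, signs $+1$ on $P$ and signs $-1$ on $Q$. Call the result $x_{PQ}$, and set $x_{QP}=-x_{PQ}$. In either order, $x_{PQ}$ transfers weight $\|x_{PQ}\|_1/2$ from $Q$ to $P$. Call the pair {\em good} if at least $b/5$ atoms are saturated, so that the transfer is at least $\alpha b/10$.

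Given $P\cup Q$, the sign vector is uniform among the $\binom{2b}{b}\ge2^{2b}/(2b+1)$ balanced ones. By Lemma~\ref{lem:count}, the pair fails to be good with probability at most $(2b+1)2^{-0.28b}$. This is less than $1/4$, because $b\ge40$. By Markov's inequality, with probability at least $1/2$ at least half of all pairs are good. Repeat the partition until this happens.

{\em The hub.} The graph of good pairs has at least $k(k-1)/4$ edges. Repeatedly delete vertices of degree less than $(k-1)/4$. This removes fewer than $k(k-1)/4$ edges, so it leaves a nonempty graph $\Gamma$ of minimum degree at least $(k-1)/4\ge k/8$.

Choose the hub $P$ uniformly from the vertices of $\Gamma$, and apply $x_{PQ}$ for every neighbor $Q$ of $P$ in $\Gamma$. Let $\rho$ be the weight gained by the atoms of $P$, summed by key. Let $\sigma'$ be $\sigma$ minus the weight lost by the other atoms. No atom loses more than $\alpha$, so $\sigma'\ge0$ and $\|\rho\|_1\le M/2$. Also
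\[
\rho+\sigma'-\sigma=\sum_{Q\sim P}\pi x_{PQ},
\qquad
\|\rho\|_1=\frac12\sum_{Q\sim P}\|x_{PQ}\|_1\ge\frac k8\cdot\frac{\alpha b}{10}=\frac M{160}.
\]
The vector $\rho$ has at most $b$ keys, which proves (ii). The triangle inequality gives (iii). Every move has sum zero, so total weight is preserved. Finally, summing $\sum_{Q\sim P}x_{PQ}$ over all vertices $P$ of $\Gamma$ gives zero, because $x_{QP}=-x_{PQ}$. This proves (i).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:abs}(i)]
Every step preserves total weight and conditional expectations. The output has at most $40d(T+1)=O(d\log(2/\eta))$ keys. Let $M_j=\|\sigma_j\|_1\le\beta^jW$, where $\beta=159/160$. Our choice of $T$ gives $\beta^T\le\eta/5760$.

The calls to {\sc Collect} contribute error at most $\eps\sum_j\|\rho_j\|_1\le\eps W$.

A call to {\sc Thin} on total weight $M$ contributes at most $\eps M/2$, by \eqref{eq:cheap} and Lemma~\ref{lem:thin}. Reducing $\sigma_J$ takes at most $50\ln n+1$ calls. By the choice of $J$, these cost at most $\beta^T\eps W/2\le\eta\eps W/2$.

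The vector $\rho_j+a_{j+1}$ has weight $M_j$ and at most $80d$ keys. Since $0.98^{35}<1/2$, reducing it takes at most $35$ calls. All these reductions together cost at most
\[
18\eps\sum_{j\ge T}M_j\le18\cdot160\,\beta^T\eps W\le\eta\eps W/2 .
\]
The three contributions sum to at most $(1+\eta)\eps W$.
\end{proof}

\section{Lower bounds}\label{app:lower}

\noindent{\bf Chains force large samples.}
Take a longest chain, and let $\kappa>8/(1-\eps)$. Give $i_j$ weight $\kappa^j$, and give all other keys weight zero. Then $\kappa^j\le w(R_j)\le2\kappa^j$. A sample with relative error $\eps$ has $a_{i_k}\le a(R_k)\le4\kappa^k$ for each $k$. If it omitted $i_j$, we would have
\[
a(R_j)\le\sum_{k<j}4\kappa^k\le8\kappa^{j-1}<(1-\eps)w(R_j).
\]
So it contains all $L$ keys.

\begin{proof}[Proof of Corollary~\ref{cor:summary}]
(i) Put $\xi=\eta/5$, $\gamma=2\eps/(1-\xi)$ and $q=\lceil4^{1/\xi}\rceil$. Suppose that a $\gamma$-rigid set contains $k\ge1$ disjoint groups of $q$ keys. Consider the $q^k$ data sets that give unit weight to one key from each group. Fix the randomness so that the summary is accurate on at least half of them.

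Two of these accurate inputs with the same state satisfy $\|w-w'\|\le2\eps k$. If they differ in $t\ge1$ groups, rigidity gives $\|w-w'\|>\gamma t$. Hence they agree in more than $\xi k$ groups. The fraction of inputs that agree with a given one in more than $\xi k$ groups is at most $2^kq^{-\xi k}\le2^{-k}$. Therefore $2^B2^{-k}\ge1/2$, so $k\le B+1$ and $d(\gamma)<q(B+2)$. Apply Theorem~\ref{thm:abs}(i) with parameters $\gamma$ and $\xi$, and note that $(1+\xi)\gamma\le(2+\eta)\eps$.

(ii) Take any $2k+2$ keys and arrange them in $k+1$ pairs. For $z\in\R^{k+1}$ with $\|z\|_1=1$, let $p(z)$ put weight $|z_t|$ on the first key of pair $t$ if $z_t\ge0$, and on the second key otherwise. The map $p$ is continuous, and $p(z)$ and $p(-z)$ have disjoint supports. By the Borsuk--Ulam theorem, for some $z$ these two vectors have the same image in $\R^k$. Then $\|p(z)-p(-z)\|\le2\eps$. Hence $d(2\eps)\le2k+1$, and Theorem~\ref{thm:abs}(i) applies.

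(iii) Take a longest chain. For each $S\subseteq\{1,\ldots,L\}$, give $i_j$ weight $10^j$ if $j\in S$, and give all other keys weight zero. The weight of $R_j$ is at least $10^j$ if $j\in S$, and at most $2\cdot10^{j-1}$ otherwise. Answers with relative error $1/2$ therefore determine $S$. For some choice of the randomness, the summary is accurate on half of these $2^L$ inputs, so $L\le B+1$. Now apply Theorem~\ref{thm:rel}(i).
\end{proof}

\end{document}
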